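\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pt}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mass-subcritical Klein-Gordon equation]
{Large data scattering for the radial defocusing Klein-Gordon equation below the mass-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35L71; Secondary 35B40, 35P25}
\keywords{asymptotic completeness, mass-subcritical nonlinearity}

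\begin{abstract}
Large solutions of the defocusing Klein-Gordon equation $(\Box+1)u+|u|^{p-1}u=0$ on $\R^{1+d}$, $d\ge3$, are known to scatter for $1+4/d\le p\le 1+4/(d-2)$. We prove scattering below the mass-critical power $1+4/d$ for radial data of any size whose energy density has a finite first moment. The result covers all powers above the Strauss exponent, and all $p>1+4/(d+2)$ when $d\ge5$. It also gives scattering for generic radial data of finite energy. The main step is an approximate pseudo-conformal law on hyperboloids, which we construct from the Fourier series expansion of the nonlinearity due to Masaki and Segata.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of large solutions to the defocusing Klein-Gordon equation
\begin{equation}\label{KG}
\left\{
\begin{aligned}
&(\Box+1)u+|u|^{p-1}u=0,\qquad t\in\R,\ x\in\R^d,\\
&(u,\pt_tu)|_{t=0}=(u_0,u_1)\in H^1\times L^2.
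\end{aligned}
\right.
\end{equation}
Here $\Box=\pt_t^2-\Delta$, $d\ge3$, $u$ is real-valued, and the power is mass-subcritical: $1<p<1+4/d$. There is a unique solution of finite energy. It is global, conserves the energy, and depends continuously on the data \cite{GV2}. We say that $u$ \emph{scatters} if there are solutions $u_\pm$ of $(\Box+1)u_\pm=0$ such that
\[
\|(u-u_\pm,\pt_tu-\pt_tu_\pm)(t)\|_{H^1\times L^2}\to0\qquad\text{as }t\to\pm\infty .
\]
Our question is whether this holds without any smallness of the data.

We first recall what is known. Scattering fails for $p\le1+2/d$ by Glassey \cite{G} and Matsumura \cite{Ma}. The large data theory began with Morawetz and Strauss \cite{MoS}. Scattering of all finite energy solutions was proved for $1+4/d<p<1+4/(d-2)$ by Brenner \cite{Br} and Ginibre and Velo \cite{GV3}. Nakanishi \cite{N1,N2} treated $d=1,2$ and the energy-critical power. The mass-critical power $p=1+4/d$ was reached by Killip, Stovall and Visan \cite{KSV} for $d=2$, by Ikeda, Inui and Okamoto \cite{IIO} for $d=1$, and by Cheng, Guo and Masaki \cite{CGM} for $d\ge3$.

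For $1+2/d<p<1+4/d$, the results that we know of all require small data. Strauss \cite{St2} treated the powers above the exponent
\[
p_{\mathrm{St}}(d)=\frac{d+2+\sqrt{d^2+12d+4}}{2d}.
\]
Hayashi and Naumkin \cite{HN} lowered the threshold to $1+4/(d+2)$ in weighted spaces, and Georgiev and Lucente \cite{GL} proved decay for $p>1+2/d$ when $d\le3$. See also Guo and Shen \cite{GS} for small radial data and the nonlinearity $u^2$ in three dimensions.

For the defocusing Schr\"odinger equation, in contrast, large localized solutions have been known to scatter in this range since Tsutsumi and Yajima \cite{TY}; see \cite{BGTV,SW} for refinements. The reason is the pseudo-conformal law \cite{GV1}. Equation \eqref{KG} has no such law, and it has no conserved mass from which to build one.

In this paper we construct a substitute for the pseudo-conformal law. The starting point is the idea of Masaki and Segata \cite{MS1,MS2} of expanding the nonlinearity in a Fourier series in the phase. They applied it to a prescribed small asymptotic profile, in order to solve the final state problem for $p=1+2/d$. In \cite{CGM} it is applied to a solution of the limiting Schr\"odinger equation. Here it is applied to the unknown solution itself. The resonant harmonic determines a potential energy, and the other harmonics determine a normal form correction.

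\medskip
To state the result, we set
\[
p_*(d):=1+\max\Big\{\frac{8}{3d-1},\frac4{d+2}\Big\},
\]
\[
\|(u_0,u_1)\|_\Sigma^2:=\int_{\R^d}(1+|x|)(u_0^2+|\nabla u_0|^2+u_1^2)\,dx .
\]

\begin{theorem}\label{thm}
Let $d\ge3$ and $p_*(d)<p<1+4/d$.
\begin{enumerate}
\item[(i)] Let $L>0$ be arbitrary. If $(u_0,u_1)$ is radial and $\|(u_0,u_1)\|_\Sigma\le L$, then the solution of \eqref{KG} scatters and
\begin{equation}\label{ST}
\iint_{\R^{1+d}}|u|^{p+1}\,dx\,dt\le C(d,p,L).
\end{equation}
\item[(ii)] The data whose solutions scatter form a dense $G_\delta$ subset of $H^1_{\mathrm{rad}}\times L^2_{\mathrm{rad}}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have $p_*(3)=2=p_{\mathrm{St}}(3)$, $p_*(4)=19/11<p_{\mathrm{St}}(4)$, and $p_*(d)=1+4/(d+2)<p_{\mathrm{St}}(d)$ for $d\ge5$. Thus large radial solutions scatter for all the mass-subcritical powers of the small data theory in \cite{St2}, and for all those in \cite{HN} when $d\ge5$.
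\end{remark}

\begin{remark}
The theorem does not cover non-radial data or the powers $1+2/d<p\le p_*(d)$. Both restrictions come mainly from the pointwise bound in Lemma \ref{lem:V}.
\end{remark}

Section \ref{sec:outline} introduces the almost monotone functional and derives Theorem \ref{thm} from Propositions \ref{prop:scat}, \ref{prop:start} and \ref{prop:main}. These are proved in Sections \ref{sec:scat}, \ref{sec:start} and \ref{sec:main}, respectively.

\section{Outline of the proof of Theorem \ref{thm}}\label{sec:outline}

From now on $d$ and $p$ are as in Theorem \ref{thm}. We write
\[
f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad a=\frac{d(p-1)}2\in(1,2).
\]

\subsection{Reduction to a space-time bound}

\begin{proposition}\label{prop:scat}
\textup{(i)} A radial finite energy solution of \eqref{KG} which belongs to $L^{p+1}(\R^{1+d})$ scatters.

\textup{(ii)} The data whose solutions scatter form a $G_\delta$ subset of $H^1\times L^2$.
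\end{proposition}

Radial data with finite $\Sigma$ norm are dense in $H^1_{\mathrm{rad}}\times L^2_{\mathrm{rad}}$. It therefore suffices to prove \eqref{ST}, and by time reversal we only consider $t>0$. In the rest of this section, and in Sections \ref{sec:start} and \ref{sec:main}, $u$ is as in Theorem \ref{thm}(i) and constants may depend on $d,p,L$.

\subsection{The equation on hyperboloids}

As in \cite{K,D,LS}, we write $(t,x)=\tau(\cosh y,\omega\sinh y)$ inside the light cone and regard $(y,\omega)$ as polar coordinates on the hyperbolic space $\HH^d$. Then $dx\,dt=\tau^d\,d\tau\,d\mathrm{vol}$. With $'=\pt_\tau$, the function $w=\tau^{d/2}u$ solves
\begin{equation}\label{w}
w''+(1+A)w+g=0,\qquad g=\tau^{-a}f(w),
\end{equation}
where
\[
A=\tau^{-2}(-\Delta_{\HH}-\nu),\qquad \nu=\frac{d(d-2)}4 .
\]
Let $\|\cdot\|$ and $\ip{\cdot,\cdot}$ be the norm and inner product of $L^2(\HH^d)$. Since $-\Delta_\HH\ge\nu+\frac14$, we have $\|A^{1/2}h\|\simeq\tau^{-1}\|\nabla_\HH h\|$. The Sobolev and H\"older inequalities give
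\begin{equation}\label{GN}
\tau^{-a}\|h\|_{L^{p+1}}^{p+1}\lesssim\|A^{1/2}h\|^a\|h\|^{p+1-a}.
\end{equation}
We separate low and high frequencies by $R=(1+A)^{-1}$ and $Q=1-R=AR$. These operators satisfy
\begin{equation}\label{AQ}
A'=-\frac2\tau A,\qquad Q'=-R'=-\frac2\tau QR .
\end{equation}
The kinetic part of our functional is
\[
K(\tau):=\frac12\ip{Aw,w}+\frac12\ip{Qw',w'}.
\]

\begin{proposition}\label{prop:start}
We have $(w,w')\in C([d,\infty);H^1\times L^2(\HH^d))$ and
\begin{equation}\label{start}
\sup_{\tau\ge d}\big(\|w\|^2+\|w'\|^2+K\big)+\int_d^\infty K(\tau)\frac{d\tau}\tau\lesssim1 .
\end{equation}
Moreover, for $T\ge1$,
\begin{equation}\label{ext}
\iint_{0<t<|x|+T}(u^2+|u|^{p+1})\,dx\,dt\lesssim T .
\end{equation}
\end{proposition}

The integral bound in \eqref{start} is a Morawetz estimate of the kind used by Nakanishi \cite{N1}. It shows that $K$ is small at some time, but it gives no polynomial decay.

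\subsection{Choice of an almost monotone functional}

We introduce the complex amplitudes
\[
z=w+iw',\qquad \zeta=Rz=|\zeta|e^{i\theta}.
\]
Then $A\zeta=Qz$, and the spectral theorem gives
\begin{equation}\label{zK}
\|A^{1/2}w\|+\|A^{1/2}\zeta\|+\|Qz\|\lesssim K^{1/2}.
\end{equation}
By \eqref{w} and \eqref{AQ},
\begin{equation}\label{zeta}
\zeta'=-i\zeta+\cE,\qquad \cE:=-i(Qw+Rg)+\frac2\tau RQz .
\end{equation}
Following \cite{MS1,MS2}, we expand
\[
f(\Re\zeta)=|\zeta|^p\sum_{n\ge1}c_n\cos n\theta,\qquad
c_n=\frac1\pi\int_{-\pi}^\pi f(\cos\theta)\cos n\theta\,d\theta .
\]
Here $c_1>0$ and $c_n=0$ for even $n$. Also $\sum|c_n|<\infty$, because $f(\cos\theta)$ is $C^1$. We define
\[
P(\tau):=\frac{c_1}{p+1}\tau^{-a}\int_{\HH^d}|\zeta|^{p+1},\qquad H:=K+P .
\]
Since $w=\Re\zeta+Qw$, it follows from \eqref{GN}, \eqref{start} and \eqref{zK} that
\begin{equation}\label{PK}
P\lesssim K^{a/2},\qquad \tau^{-a}\|w\|_{L^{p+1}}^{p+1}\lesssim P+K^{\frac{p+1}2}.
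\end{equation}

The main nonlinear term in $H'$ will be $-\tau^{-a}\Im\int\Phi(\zeta)A\zeta$, where
\begin{equation}\label{Phi}
\Phi(\zeta):=f(\Re\zeta)+ic_1|\zeta|^{p-1}\Im\zeta
=|\zeta|^p\Big(c_1e^{i\theta}+\sum_{n\ge3}c_n\cos n\theta\Big).
\end{equation}
The coefficient $c_1$ in $P$ has removed the harmonic $e^{-i\theta}$, which is the only one that resonates with $A\zeta$. The remaining harmonics can be integrated in time by means of the next lemma.

\begin{lemma}\label{lem:N}
There is a function $N\in C^1(\mathbb C;\mathbb C)$, positively homogeneous of degree $p$, such that $(1-i\pt_\theta)N=\Phi$.
\end{lemma}

\begin{proof}
Take
\[
N(\zeta)=\frac{|\zeta|^p}2\Big(c_1e^{i\theta}+\sum_{n\ge3}c_n\Big(\frac{e^{in\theta}}{n+1}-\frac{e^{-in\theta}}{n-1}\Big)\Big).
\]
The series and its derivative in $\theta$ converge uniformly, and $p>1$.
\end{proof}

The following inequality replaces the pseudo-conformal law.

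\begin{proposition}\label{prop:main}
There are $\delta,\eta_0,C_*>0$ with the following property. If $d\le T\le T'\le2T$ and $\eta:=\sup_{[T,T']}H\le\eta_0$, then
\begin{equation}\label{PC}
T'H(T')+(a-1)\int_T^{T'}P\,d\tau\le TH(T)+C_*(\eta^\delta+T^{-1})T\eta .
\end{equation}
\end{proposition}

It is essential that the error is superlinear in $\eta$, apart from the term with $T^{-1}$, whereas the Morawetz estimate only gives $O(\eta^{1/2})$. The normal form makes up the difference. It leaves only errors with an extra derivative or an extra factor of the nonlinearity, and these obey better local energy estimates.

\begin{proof}[Proof of Theorem \ref{thm}]
Decrease $\eta_0$ and choose $T_*\ge d$ so that $C_*(\eta_0^\delta+T_*^{-1})\le1/4$. By \eqref{start} and \eqref{PK}, there is $T_0\ge T_*$, bounded in terms of $d,p,L$, with $H(T_0)\le\eta_0/2$.

Suppose that $T\ge T_*$ and $H(T)\le\eta_0/2$. As long as $T'\le2T$ and $\eta=\sup_{[T,T']}H\le\eta_0$, \eqref{PC} gives $\eta\le H(T)+\eta/4$. By continuity,
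\[
\sup_{[T,2T]}H\le\tfrac43H(T),\qquad\text{and then}\qquad H(2T)\le\tfrac23H(T).
\]
With $T_j=2^jT_0$, we obtain $\sup_{[T_j,T_{j+1}]}H\le(2/3)^j\eta_0$. Another use of \eqref{PC} yields
\[
T_{j+1}H(T_{j+1})+(a-1)\int_{T_j}^{T_{j+1}}P\,d\tau
\le\Big(1+C(2/3)^{\delta j}+C2^{-j}\Big)T_jH(T_j).
\]
Hence $T_jH(T_j)$ is bounded, and summation in $j$ gives
\[
\sup_{\tau\ge T_0}\tau H(\tau)+\int_{T_0}^\infty P\,d\tau\lesssim1 .
\]
By \eqref{PK},
\[
\iint_{\tau\ge T_0}|u|^{p+1}\,dx\,dt=\int_{T_0}^\infty\tau^{-a}\|w\|_{L^{p+1}}^{p+1}\,d\tau
\lesssim\int_{T_0}^\infty\big(P+\tau^{-\frac{p+1}2}\big)d\tau\lesssim1 .
\]
The rest of the half space $t>0$ lies in $\{t<|x|+T_0\}$, where \eqref{ext} applies. This proves \eqref{ST}, and Proposition \ref{prop:scat} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:scat}}\label{sec:scat}

The assumptions on $p$ imply
\[
\kappa_1:=2-\frac{(d-2)(p-1)}2>0,\qquad \kappa_2:=\frac{(d-1)(p-1)}2-1>0 .
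\]
Let $\delta<\min(1,\kappa_1,\kappa_2)$ be a small positive number depending only on $d$ and $p$, and set
\[
\sigma(r)=r\max(r,r^{-1})^\delta,\qquad \|h\|_\pm=\|\sigma^{\pm1/2}h\|_{L^2}.
\]
The weight $\sigma$ is increasing and $\sigma\ge r$.

We need a Morawetz multiplier both on $\R^d$ and on large hyperboloids. For $1\le T\le\infty$, consider the metric $dr^2+\varrho(r)^2d\omega^2$, where $\varrho=T\sinh(r/T)$ and $\varrho=r$ if $T=\infty$. Let $\nabla$ and $\Delta$ be its gradient and Laplacian. Hardy's inequality and the spectral gap give
\begin{equation}\label{Hardy}
\|h/r\|_{L^2}+T^{-1}\|h\|_{L^2}\lesssim\|\nabla h\|_{L^2}.
\end{equation}
The multiplier below is a sum of those in \cite{Ste,MeS}, which go back to Morawetz \cite{Mo}.

\begin{lemma}\label{lem:B}
There is a skew-symmetric operator $B=\phi\pt_r+\frac12\psi$, with radial $\phi\ge0$ and $\psi=\operatorname{div}(\phi\pt_r)\ge0$, such that for real $h$, uniformly in $T$,
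\begin{gather}
|Bh|\lesssim|\nabla h|+(r^{-1}+T^{-1})|h|,\label{B1}\\
\|\nabla h\|_-^2+\|h/r\|_-^2\le C\ip{-\Delta h,Bh}+CT^{-1}\|\nabla h\|_{L^2}^2,\label{B2}\\
\ip{f(h),Bh}\ge0 .\label{B3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\phi=\sum_{l\in\mathbb Z}2^{-\delta|l|}r/(r+2^l)$ and write $\pt_r\varrho/\varrho=r^{-1}+b$. For $j\le2$ we have
\[
|r^j\pt_r^j\phi|\lesssim1,\qquad 0\le b\le\min(T^{-1},rT^{-2}),\qquad|\pt_r^jb|\lesssim T^{-1-j}.
\]
Also $\psi=\psi_0+(d-1)b\phi$, where $\psi_0=\pt_r\phi+(d-1)\phi/r$. This gives \eqref{B1}. Integration by parts gives $\ip{f(h),Bh}=\frac{p-1}{2}\int\psi F(h)$, which is \eqref{B3}, and
\[
\ip{-\Delta h,Bh}=\int\Big(\pt_r\phi\,|\pt_rh|^2+(r^{-1}+b)\phi\,(|\nabla h|^2-|\pt_rh|^2)-\frac14(\Delta\psi)h^2\Big).
\]
The term with $2^l\simeq r$ shows that $\phi/r\ge\pt_r\phi\gtrsim\sigma^{-1}$. Since $d\ge3$, for every $\lambda>0$,
\[
-\Big(\pt_r^2+\frac{d-1}r\pt_r\Big)\Big(\frac{\lambda}{(r+\lambda)^2}+\frac{d-1}{r+\lambda}\Big)\ge\frac{2\lambda}{r(r+\lambda)^3}.
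\]
As $b\,\pt_r\psi_0\le0$, it follows that $-\Delta\psi_0\gtrsim r^{-2}\sigma^{-1}$. Finally $|\Delta(b\phi)|\lesssim T^{-2}(r^{-1}+T^{-1})$, and by \eqref{Hardy} this term contributes $O(T^{-1}\|\nabla h\|_{L^2}^2)$.
\end{proof}

Take $T=\infty$ and let $u$ be a finite energy solution. Differentiating $\ip{\pt_tu,Bu}$ gives the Morawetz estimate
\begin{equation}\label{Mor}
\int_\R\big(\|\nabla u\|_-^2+\|u/r\|_-^2\big)dt\lesssim\int_{\R^d}e(0,x)\,dx,
\end{equation}
where
\[
e=\tfrac12(|\pt_tu|^2+|\nabla u|^2)+W(u),\qquad W(u)=\tfrac12u^2+F(u).
\]
As usual, one proves this first with $f$ truncated to a Lipschitz function, and then uses weak compactness and uniqueness. The same estimate holds for the free equation. If $u$ is radial, then $|u|\lesssim\min(r^{-\frac{d-2}2},r^{-\frac{d-1}2})$ by \cite{St1}. Hence
\begin{equation}\label{flatV}
\sigma|u|^{p-1}\lesssim1+r^{-1}.
\end{equation}

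\begin{remark}\label{rem:reg}
These bounds justify the identities used below for radial solutions of finite energy. By \eqref{Mor} and \eqref{flatV}, $\sigma^{1/2}f(u)\in L^2_{\mathrm{loc}}(\R^{1+d})$. Pairing the equation with $\sigma^{-1}u$ shows that $\sigma^{-1/2}\pt_tu\in L^2_{\mathrm{loc}}$ as well. Thus $f(u)\pt_{t,x}u$ is locally integrable. Mollifiers converge in the weighted spaces involved, since the weights are locally of class $A_2$. So the local energy and momentum identities hold for $u$. Applied to differences of mollifications, they show that $(w,w')$ is continuous in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$. On $\HH^d$ we mollify by convolution with a radial kernel of small support, which commutes with $\Delta_\HH$ and with isometries.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:scat}]
Let $\Psi=\sqrt{1-\Delta}\,u+i\pt_tu$ and $U(t)=e^{-it\sqrt{1-\Delta}}$. Then
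\begin{equation}\label{Duh}
U(-t)\Psi(t)=\Psi(0)-i\int_0^tU(-s)f(u(s))\,ds,
\end{equation}
and scattering means that \eqref{Duh} converges in $L^2$. We treat $t\to+\infty$.

(i) The dual of \eqref{Mor} for the free equation is
\[
\Big\|\int U(-s)\pt_jG(s)\,ds\Big\|_{H^{-1}}^2\lesssim\int\|G(s)\|_+^2\,ds .
\]
Let $\chi\in C_c^\infty(\R^d)$ equal $1$ near the origin. By \eqref{Mor} and \eqref{flatV}, the right side is finite for $G=\chi f(u)$ and for $G=\pt_j((1-\chi)f(u))$. Hence the Fourier transform of \eqref{Duh} converges in $L^2(|\xi|\ge\lambda)$ for every $\lambda>0$.

It remains to exclude concentration at $\xi=0$. Let $v=e^\Delta u$, so that $\pt_t^2v=e^\Delta(\Delta u-u-f(u))$. By Young's inequality and the energy bound,
\[
\|\pt_t^2v(t)\|_{L^{p+1}}\lesssim\|u(t)\|_{L^{p+1}}+\|u(t)\|_{L^{p+1}}^p\lesssim\|u(t)\|_{L^{p+1}}.
\]
Thus $v$ and $\pt_t^2v$, and therefore $\pt_tv$, belong to $L^{p+1}(\R^{1+d})$. For $\mu\ge1$,
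\[
\Big|\frac d{dt}\|e^{\mu\Delta}\Psi\|_{L^2}^2\Big|
=2\Big|\int f(u)\,e^{2\mu\Delta}\pt_tu\,dx\Big|
\le2\|u\|_{L^{p+1}}^p\|\pt_tv\|_{L^{p+1}}.
\]
The right side is integrable in $t$ and independent of $\mu$. Given $\varepsilon>0$, we can thus choose first $t_0$ and then $\mu$ so that $\sup_{t\ge t_0}\|e^{\mu\Delta}\Psi(t)\|_{L^2}<\varepsilon$. This proves (i).

(ii) Let $\hat\varphi\in C_c^\infty$ and $q=\max(2,p)$. The free decay estimate $\|U(s)\varphi\|_{L^m}\lesssim_\varphi s^{-d(\frac12-\frac1m)}$, $2\le m\le\infty$, gives
\[
\int|f(u(s))|\,|U(s)\varphi|\,dx\le\|u(s)\|_{L^q}^p\|U(s)\varphi\|_{L^{q/(q-p)}}\lesssim_\varphi s^{-\min(a,\frac d2)},
\]
uniformly for data of bounded energy. So \eqref{Duh} has a weak limit $\Psi_+$, whose pairing with $\varphi$ is continuous in the data. Consequently
\[
\mathcal D:=\int e(0,x)\,dx-\tfrac12\|\Psi_+\|_{L^2}^2
\]
is a nonnegative upper semicontinuous function of the data, and its zero set is $G_\delta$. Recall that $\int e\,dx=\frac12\|\Psi\|_{L^2}^2+\int F(u)\,dx$ is conserved. If $\mathcal D=0$, then $\|\Psi(t)\|_{L^2}\le\|\Psi_+\|_{L^2}$, so the convergence is strong. Conversely, if $u$ scatters, then $\|u(t)\|_{L^{p+1}}\to0$ and $\mathcal D=0$.
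\end{proof}

\section{Proof of Proposition \ref{prop:start}}\label{sec:start}

The Sobolev inequality gives $\int(1+|x|)e(0,x)\,dx\lesssim1$. For $s\in\R$, the energy identity below the cone $t=|x|+s$ shows that
\[
\int_{|x|>-s}W(u(|x|+s,x))\,dx\qquad\text{and}\qquad\sup_{t>0}\int_{|x|>t-s}e(t,x)\,dx
\]
are both at most $\int_{|x|>-s}e(0,x)\,dx$. Integrating the first bound over $s<T$ gives \eqref{ext}. Integrating the second over $s<0$ gives
\begin{equation}\label{out}
\sup_{t>0}\int(|x|-t)_+\,e(t,x)\,dx\lesssim1 .
\end{equation}

Next we multiply \eqref{KG} by $(t\pt_t+x\cdot\nabla+\frac{d-1}2)u$. This produces a current with time component
\[
te+\pt_tu\,x\cdot\nabla u+\tfrac{d-1}2u\,\pt_tu\ \ge\ -\big(C+(|x|-t)_+\big)e
\]
and with space-time divergence
\[
(d+1)W(u)-\tfrac{d-1}2(u^2+|u|^{p+1})\le(d+1)W(u).
\]
Its flux through a hyperboloid is $(\tau e_w-\frac12ww')\,d\mathrm{vol}$, where
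\[
e_w=\tfrac12\big(|w'|^2+(1-\nu\tau^{-2})w^2+\tau^{-2}|\nabla_\HH w|^2\big)+\tau^{-a}F(w).
\]
For $\tau\ge d$ we have $\nu\tau^{-2}\le\frac14$, so $\tau e_w-\frac12ww'\ge\frac\tau2e_w\ge0$. We integrate the divergence over $\{0<t<t_1,\ t^2-|x|^2<\tau^2\}$, use \eqref{ext} and \eqref{out}, and let $t_1\to\infty$. The result is
\[
E(\tau):=\int_{\HH^d}e_w\lesssim1\qquad(\tau\ge d).
\]
By the local energy inequality for \eqref{w}, the tails of this integral are uniformly small on compact intervals of $\tau$. With Remark \ref{rem:reg}, this gives the asserted continuity.

By \eqref{w} and \eqref{AQ},
\[
E'=-\frac1\tau\Big(\ip{Aw,w}+a\tau^{-a}\int F(w)\Big).
\]
Hence $\ip{Aw,w}$ and $\tau^{-a}\|w\|_{L^{p+1}}^{p+1}$ have bounded integrals with respect to $d\tau/\tau$. For the other part of $K$ we use
\begin{equation}\label{equi}
\ip{Qw,w'}'=\ip{Qw',w'}-\ip{Aw,w}-\ip{g,Qw}-\frac2\tau\ip{QRw,w'}.
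\end{equation}
Both $\ip{Qw,w'}$ and $\ip{QRw,w'}$ are bounded. By \eqref{GN} and the bound on $E$,
\[
|\ip{g,Qw}|\le\tau^{-a}\big(\|w\|_{L^{p+1}}^{p+1}+\|Qw\|_{L^{p+1}}^{p+1}\big)\lesssim\tau^{-a}\|w\|_{L^{p+1}}^{p+1}+\ip{Aw,w}.
\]
Dividing \eqref{equi} by $\tau$ and integrating, we obtain \eqref{start}.\qed

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}

We fix $J=[T,T']$ as in the proposition, with $0<\eta\le\eta_0\le1$. Section \ref{ss:pre} collects weighted inequalities, Section \ref{ss:led} contains the local energy estimates, and Section \ref{ss:nf} carries out the normal form. All constants are independent of $T$, $T'$ and $\eta$.

We put $r=Ty$ and use the notation $\nabla,\Delta,\varrho,\|\cdot\|_\pm$ of Section \ref{sec:scat}. We keep the measure $d\mathrm{vol}=T^{-d}\varrho^{d-1}dr\,d\omega$. On $J$,
\[
A=-\vartheta\Delta-\nu\tau^{-2},\qquad\vartheta=T^2/\tau^2\in[\tfrac14,1],\qquad\|A^{1/2}h\|\simeq\|\nabla h\|.
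\]
The rescaled Lorentz boosts $D_j=T^{-1}(t\pt_{x_j}+x_j\pt_t)$ are Killing fields on $\HH^d$, so they commute with $\pt_\tau$, $A$ and $R$. For radial $h$ we have $D_jh=\omega_j\pt_rh$, and thus $|Dh|=|\nabla h|$. We set
\[
\|h\|_X^2=\int_J\|h\|_-^2\,d\tau,\qquad
\|h\|_{X^*}^2=\int_J\|h\|_+^2\,d\tau,
\]
\[
\|h\|_Y=\|h/r\|_X+\eta^{1/4}\|h\|_X .
\]
Since $\sigma\ge r$ and $|J|\le T$, we have, using \eqref{Hardy},
\begin{equation}\label{triv}
T^{-1}\|h\|_X\lesssim\sup_J\|\nabla h\|,\qquad\|h\|_X\le\|h/r\|_{X^*}.
\end{equation}

\subsection{Preliminaries}\label{ss:pre}

\begin{lemma}\label{lem:H}
If $h$ is radial and tends to zero at infinity, then
\begin{align}
\|h/r\|_-&\lesssim\|\nabla h\|_-+\|h\|_-,\label{H1}\\
\|(r^{-1}+T^{-1})h\|_+&\lesssim\|\nabla h\|_+,\label{H2}\\
\|r^{-1}\nabla h\|_\pm&\lesssim\|\Delta h\|_\pm\lesssim\|Ah\|_\pm+T^{-2}\|h\|_\pm .\label{H3}
\end{align}
\end{lemma}

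\begin{proof}
For the first two inequalities we integrate $h^2\operatorname{div}Z$ by parts and apply Cauchy-Schwarz. For \eqref{H1}, take $Z=r^{\delta-2}\pt_r$, cut off to $r\le2$. Its divergence is at least $(d-3+\delta)r^{\delta-3}$ for $r\le1$. For \eqref{H2}, take $Z=\sigma\gamma\pt_r$ with $\gamma=T^{-1}\coth(r/T)\simeq r^{-1}+T^{-1}$. Its divergence is at least $(d-2)\sigma\gamma^2$.

For \eqref{H3}, write $\pt_rh=\varrho^{1-d}\int_0^r\varrho^{d-1}\Delta h$. Both functions $\sigma^{\pm1}\varrho^{1-d}$ are decreasing, so
\[
(\sigma^{\pm1}\varrho^{d-1})^{1/2}\,\frac{|\pt_rh|}r\le\frac1r\int_0^r(\sigma^{\pm1}\varrho^{d-1})^{1/2}|\Delta h|.
\]
The one-dimensional Hardy inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:R}
For every $h$ we have $\|Rh\|_\pm+\|Qh\|_\pm\lesssim\|h\|_\pm$. If $h$ is radial and tends to zero at infinity, then also
\[
\|\nabla Rh\|_\pm\lesssim\|h\|_\pm,\qquad\|\nabla Rh\|_\pm\lesssim\|\nabla h\|_\pm,\qquad\|Qh\|_+\lesssim\|\nabla h\|_+ .
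\]
\end{lemma}

\begin{proof}
Let $v=Rh$ and $m_\pm=(m_0+r)^{\pm(1+\delta)}$, where $m_0$ is a large constant. Then $|\nabla m_\pm|\le2m_\pm/m_0$. Pairing $(1+A)v=h$ with $m_\pm v$ and using \eqref{Hardy} for $m_\pm^{1/2}v$, we get
\[
\int m_\pm\big(|\nabla v|^2+(1+r^{-2})|v|^2\big)\lesssim\int m_\pm\min(1,r^2)|h|^2\lesssim\|h\|_\pm^2 .
\]
Since $\sigma^{\pm1}\lesssim m_\pm(1+r^{-2})$, this bounds $R$ and $Q=1-R$. Since $\sigma\lesssim m_+$, it also bounds $\|\nabla v\|_+$. To bound $\|\nabla v\|_-$ by $\|h\|_-$, use $\sigma^{-1}\lesssim m_-+r^{-2}\sigma^{-1}$ together with \eqref{H3} and $Av=Qh$.

The second radial estimate follows from $|\nabla Rh|=|RDh|$. For the third, let $\varphi$ be a radial test function. By \eqref{H2} and the bounds already proved,
\[
|\ip{Qh,\varphi}|\le|\ip{\nabla h,\nabla R\varphi}|+\nu T^{-2}|\ip{h,R\varphi}|\lesssim\|\nabla h\|_+\|\varphi\|_- .\qedhere
\]
\end{proof}

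The next lemma determines the exponent $p_*(d)$.

\begin{lemma}\label{lem:V}
Let $V=T^{-a}(|w|+|\zeta|)^{p-1}$. If $\delta$ is small enough, then on $J$
\[
\sigma V\lesssim\eta^\delta(r^{-1}+\eta^{1/4}).
\]
Consequently $\|Vh\|_{X^*}\lesssim\eta^\delta\|h\|_Y$.
\end{lemma}

\begin{proof}
Let $v$ be $T^{-d/2}|w|$ or $T^{-d/2}|\zeta|$. By \eqref{start}, \eqref{zK} and \eqref{PK},
\[
\int_0^\infty v^2\varrho^{d-1}dr\lesssim1,\qquad\int_0^\infty(|\pt_rv|^2+v^{p+1})\varrho^{d-1}dr\lesssim\eta .
\]
We integrate the derivatives of $v$, $v^{(p+3)/2}$ and $v^2$ from $r$ to $\infty$. Cauchy-Schwarz and $\varrho\ge r$ give
\[
v^2\lesssim\eta\,r^{2-d},\qquad v^{\frac{p+3}2}\lesssim\eta\,r^{1-d},\qquad v^2\lesssim\eta^{1/2}r^{1-d}.
\]
The condition $p>p_*(d)$ says that
\[
\varepsilon_1:=(d+2)(p-1)-4>0,\qquad\varepsilon_2:=(3d-1)(p-1)-8>0 .
\]
The three bounds on $v$ give, in the same order,
\begin{alignat*}{2}
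r^2V&\lesssim\eta^{\varepsilon_1/8}(\eta^{1/4}r)^{\kappa_1}&\qquad&\text{for }r\le\eta^{-1/4},\\
\eta^{-1/4}rV&\lesssim\eta^{\min(\varepsilon_1,\varepsilon_2)/(2p+6)}&&\text{for }\eta^{-1/4}\le r\le\eta^{-3/4},\\
\eta^{-1/4}rV&\lesssim\eta^{\varepsilon_2/8}(\eta^{3/4}r)^{-\kappa_2}&&\text{for }r\ge\eta^{-3/4}.
\end{alignat*}
In the second line the bound is a power of $r$, so it suffices to check the two endpoints. For small $\delta$, each right side is $O(\eta^\delta\max(r,r^{-1})^{-\delta})$ in its region.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $v\in C(J;H^1)\cap C^1(J;L^2)$ solve $v''+(1+A)v=G_1+G_2$, and put
\[
\mathcal M=\sup_J(\|\nabla v\|+\|v'\|)+\|G_1\|_{X^*}+\|G_2\|_{L^1(J;L^2)}.
\]
Then
\[
\|\nabla v\|_X+\|v/r\|_X\lesssim\mathcal M,\qquad\|v'\|_X\lesssim\|v\|_X+\mathcal M .
\]
\end{lemma}

\begin{proof}
By mollification we may assume that $\mathcal N:=\|\nabla v\|_X+\|v/r\|_X$ is finite. The operator $B$ is skew-symmetric and independent of $\tau$, so
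\[
\ip{v',Bv}'=-\vartheta\ip{-\Delta v,Bv}+\ip{G_1+G_2,Bv}.
\]
By \eqref{B1}, \eqref{Hardy} and \eqref{triv}, we have $\|Bv\|\lesssim\mathcal M$ and $\|Bv\|_X\lesssim\mathcal N+\mathcal M$. Hence \eqref{B2} gives $\mathcal N^2\lesssim\mathcal M^2+\mathcal M\mathcal N$, which is the first estimate.

For the second, we pair the equation with $\sigma^{-1}v$ and integrate over $J$. Since $\sigma^{-1}\le r^{-1}$ and $|\nabla\sigma^{-1}|\lesssim(r\sigma)^{-1}$, we obtain
\[
\|v'\|_X^2\lesssim\|v\|_X^2+\mathcal N^2+\mathcal M\mathcal N+\mathcal M^2 .\qedhere
\]
\end{proof}

\subsection{Local energy estimates}\label{ss:led}

We split the nonlinearity as
\[
g=g_0+g_1,\qquad g_0=\tau^{-a}f(Rw)=\tau^{-a}f(\Re\zeta).
\]

\begin{proposition}\label{prop:led}
If $\eta_0$ is small enough, then
\begin{gather}
\|g_1\|_{X^*}+\|Qg\|_{X^*}\lesssim\eta^{\frac12+\delta},\label{L1}\\
\|Qz\|_X+\|\nabla\zeta\|_Y+\|\cE\|_Y+\|\nabla\cE\|_X\lesssim\eta^{\frac12}.\label{L2}
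\end{gather}
Moreover, if $\Theta\in C^1(\mathbb C)$ is positively homogeneous of degree $p$, then $h=\tau^{-a}\Theta(\zeta)$ satisfies
\begin{equation}\label{L3}
\|h\|_X+T^{-1}\|h\|_{X^*}+\|\nabla h\|_{X^*}\lesssim_\Theta\eta^{\frac12+\delta}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the nonlinear Morawetz estimate.}
By \eqref{w} and \eqref{B3},
\[
\ip{w',Bw}'\le-\vartheta\ip{-\Delta w,Bw}.
\]
Also $|\ip{w',Bw}|\lesssim\|w'\|\|\nabla w\|\lesssim\eta^{1/2}$. Hence \eqref{B2} and Lemma \ref{lem:R} give
\begin{equation}\label{M1}
\|\nabla w\|_X+\|w/r\|_X+\|\nabla Rw\|_X\lesssim\eta^{1/4}.
\end{equation}

\emph{Step 2: the forcing terms.}
Put $\Lambda=\|\nabla g_0\|_{X^*}+\|g_1\|_{X^*}$. By Lemma \ref{lem:R},
\begin{equation}\label{Lam1}
\|Qg\|_{X^*}+\|\nabla Rg\|_{X^*}\lesssim\Lambda .
\end{equation}
Since $|\nabla g_0|\lesssim V|\nabla Rw|$ and $|g_1|\lesssim V|Qw|$, Lemma \ref{lem:V} gives
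\begin{equation}\label{Lam2}
\Lambda\lesssim\eta^\delta\big(\|\nabla Rw\|_Y+\|Qw\|_Y\big).
\end{equation}
The right side is finite by \eqref{M1}, \eqref{triv}, \eqref{H1} and \eqref{H3}, because $Qw=w-Rw=ARw$.

\emph{Step 3: the linear estimate.}
Let $G=2Q'w'+Q''w$. By \eqref{AQ} and the spectral theorem, $\|G\|+\|\nabla G\|\lesssim T^{-1}\eta^{1/2}$. We have
\begin{align*}
(\pt_\tau^2+1+A)Qw&=-Qg+G,\\
(\pt_\tau^2+1+A)D_jRw&=-D_jRg-D_jG .
\end{align*}
Both $v=Qw$ and $v=D_jRw$ satisfy $\|\nabla v\|+\|v'\|\lesssim K^{1/2}$. Lemma \ref{lem:lin} and \eqref{Lam1} therefore yield
\begin{equation}\label{M2}
\|\nabla v\|_X+\|v/r\|_X\lesssim\eta^{1/2}+\Lambda\qquad\text{for }v=Qw,\ D_jRw .
\end{equation}
Since $Rw$ is radial,
\[
|Qw|=|ARw|\lesssim|\nabla DRw|+(r^{-1}+T^{-1})|DRw|+T^{-2}|Rw|.
\]
So \eqref{M2} and \eqref{triv} give $\|Qw\|_X\lesssim\eta^{1/2}+\Lambda$. Combining this with \eqref{M1} and \eqref{M2}, we find
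\[
\|\nabla Rw\|_Y+\|Qw\|_Y\lesssim\eta^{1/2}+\Lambda .
\]
For small $\eta_0$, \eqref{Lam2} now implies $\Lambda\lesssim\eta^{\frac12+\delta}$. This proves \eqref{L1} and
\begin{equation}\label{M3}
\|Qw\|_X+\|\nabla Qw\|_X\lesssim\eta^{1/2}.
\end{equation}

\emph{Step 4: time derivatives.}
We have $(Qw)'=Qw'+Q'w$ and $(D_jRw)'=D_jRw'-D_jQ'w$. By \eqref{AQ} and Lemma \ref{lem:R},
\[
\|Q'w\|_X+\|\nabla Q'w\|_X\lesssim\|Qw\|_X .
\]
The second estimate of Lemma \ref{lem:lin}, with \eqref{M3} and \eqref{M1}, then gives
\[
\|Qw'\|_X\lesssim\eta^{1/2},\qquad\|\nabla Rw'\|_X\lesssim\eta^{1/4}.
\]
Thus $\|Qz\|_X\lesssim\eta^{1/2}$ and $\|\nabla\zeta\|_X\lesssim\eta^{1/4}$. By \eqref{H3} and \eqref{triv},
\[
\|r^{-1}\nabla\zeta\|_X\lesssim\|Qz\|_X+T^{-2}\|\zeta\|_X\lesssim\eta^{1/2}.
\]
Hence $\|\nabla\zeta\|_Y\lesssim\eta^{1/2}$.

\emph{Step 5: the error $\cE$.}
By \eqref{triv}, \eqref{H2} and \eqref{H3},
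\begin{align*}
\|Rg\|_X+\|\nabla Rg\|_X&\le\|r^{-1}Rg\|_{X^*}+\|r^{-1}\nabla Rg\|_{X^*}\\
&\lesssim\|\nabla Rg\|_{X^*}+\|Qg\|_{X^*}\lesssim\Lambda .
\end{align*}
The other two terms of $\cE$ in \eqref{zeta} are controlled by \eqref{M3} and by Lemma \ref{lem:R} applied to $Qz$. So $\|\cE\|_X+\|\nabla\cE\|_X\lesssim\eta^{1/2}$, and \eqref{H1} completes the proof of \eqref{L2}.

Finally, $h=\tau^{-a}\Theta(\zeta)$ satisfies $|\nabla h|\lesssim V|\nabla\zeta|$. Lemma \ref{lem:V} and \eqref{L2} bound the last term in \eqref{L3}. The other two terms are then bounded by \eqref{triv} and \eqref{H2}.
\end{proof}

\subsection{Proof of \eqref{PC}}\label{ss:nf}

Let $N$ be as in Lemma \ref{lem:N} and let $M(\zeta)=c_1|\zeta|^{p-1}F(\Re\zeta)$. We correct $H$ by the three terms
\[
S_0=-\frac1{2\tau}\ip{Qw,w'},\qquad S_1=\tau^{-a}\Re\int N(\zeta)A\zeta,\qquad S_2=\tau^{-2a}\int M(\zeta).
\]

\begin{lemma}\label{lem:S}
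If $\delta$ is small enough, then $|S_0|\lesssim T^{-1}\eta$ and $|S_1|+|S_2|\lesssim\eta^{1+\delta}$ on $J$.
\end{lemma}

\begin{proof}
The first bound follows from $|\ip{Qw,w'}|\le K$. For the others, by \eqref{zK} it suffices to prove $\|T^{-a}|\zeta|^p\|\lesssim\eta^{\frac12+\delta}$.

Write $\|h\|_{(q)}=T^{-d(\frac12-\frac1q)}\|h\|_{L^q}$, so that $\|T^{-a}|\zeta|^p\|=\|\zeta\|_{(2p)}^p$. Take $q=\max\{\frac{2d}{d-2},2+\frac8d\}$ and define $s$ by $\frac1s=\frac1q+\frac1d$. Then $q>2p$ and $2\le s\le\frac{2d}{d-2}$. Two applications of the Sobolev inequality give
\[
\|\zeta\|_{(q)}\lesssim\|D\zeta\|_{(s)}\lesssim\|D\zeta\|+\|\nabla D\zeta\|\lesssim\|A^{1/2}\zeta\|+\|A\zeta\|\lesssim\eta^{1/2}.
\]
Also $\|\zeta\|_{(p+1)}\lesssim\eta^{1/(p+1)}$. Define $\lambda\in(0,1)$ by $\frac1{2p}=\frac{1-\lambda}{p+1}+\frac\lambda q$. H\"older's inequality yields
\[
\|\zeta\|_{(2p)}^p\lesssim\eta^{\frac12+p\lambda(\frac12-\frac1q)} .\qedhere
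\]
\end{proof}

We now differentiate $\widetilde H=H+S_0+S_1+S_2$. Proposition \ref{prop:led} makes each term below integrable on $J$, so the computation can be made for mollified functions and passed to the limit, as in Remark \ref{rem:reg}.

By \eqref{w} and \eqref{AQ},
\[
K'=-\frac1\tau\big(\ip{Aw,w}+\ip{QRw',w'}\big)-\ip{g,Qw'}.
\]
Together with \eqref{equi}, this gives
\begin{equation}\label{dK}
\begin{aligned}
(K+S_0)'={}&-\frac1\tau\big(K+\ip{QRw',w'}\big)-\ip{g_0,Qw'}-\ip{g_1,Qw'}\\
&+\frac1{2\tau}\ip{g,Qw}-\frac1\tau S_0+\frac1{\tau^2}\ip{QRw,w'}.
\end{aligned}
\end{equation}
Put $k=c_1\tau^{-a}|\zeta|^{p-1}\Im\zeta$. From \eqref{zeta} and $Rg=g_0+g_1-Qg$ we obtain
\begin{equation}\label{dP}
\begin{aligned}
P'={}&-\frac a\tau P-\ip{k,Qw}-\ip{k,g_0}+\ip{k,Qg-g_1}\\
&+2c_1\tau^{-a-1}\Re\int|\zeta|^{p-1}\bar\zeta\,RQz .
\end{aligned}
\end{equation}
Let $dN$ denote the real differential of $N$. By \eqref{zeta} and \eqref{AQ},
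\[
N(\zeta)'=-(\pt_\theta N)(\zeta)+dN(\zeta)[\cE],\qquad(A\zeta)'=-iA\zeta+A\cE-\frac2\tau A\zeta .
\]
Lemma \ref{lem:N} says that $-\pt_\theta N-iN=-i\Phi$. By \eqref{Phi}, $\tau^{-a}\Phi(\zeta)=g_0+ik$. Since $A\zeta=Qw+iQw'$, we get
\begin{equation}\label{dS1}
\begin{aligned}
S_1'={}&\ip{g_0,Qw'}+\ip{k,Qw}-\frac{a+2}\tau S_1\\
&+\tau^{-a}\Re\int\big(dN(\zeta)[\cE]\,Qz+N(\zeta)A\cE\big).
\end{aligned}
\end{equation}
The rotation $\zeta'=-i\zeta$ preserves $|\zeta|$ and gives $(\Re\zeta)'=\Im\zeta$. Therefore
\begin{equation}\label{dS2}
S_2'=\ip{k,g_0}-\frac{2a}\tau S_2+\tau^{-2a}\int dM(\zeta)[\cE].
\end{equation}

In the sum of \eqref{dK}--\eqref{dS2}, the terms $\ip{g_0,Qw'}$, $\ip{k,Qw}$ and $\ip{k,g_0}$ cancel. What remains is
\begin{equation}\label{dH}
\widetilde H'=-\frac1\tau\big(K+aP+\ip{QRw',w'}\big)+I_1+\dots+I_5+\frac1\tau I_6,
\end{equation}
where
\begin{align*}
I_1&=-\ip{g_1,Qw'},&
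I_2&=\ip{k,Qg-g_1},\\
I_3&=\tau^{-a}\Re\int dN(\zeta)[\cE]\,Qz,&
I_4&=\tau^{-a}\Re\int N(\zeta)A\cE,\\
I_5&=\tau^{-2a}\int dM(\zeta)[\cE],
\end{align*}
and
\begin{align*}
I_6={}&\frac12\ip{g,Qw}+2c_1\tau^{-a}\Re\int|\zeta|^{p-1}\bar\zeta\,RQz\\
&+\frac1\tau\ip{QRw,w'}-S_0-(a+2)S_1-2aS_2 .
\end{align*}

We have $|dN(\zeta)|\lesssim|\zeta|^{p-1}$ and $|dM(\zeta)|\lesssim|\zeta|^{2p-1}$. Integrating by parts once in $I_4$, we find
\begin{align*}
\int_J|I_1|\,d\tau&\le\|g_1\|_{X^*}\|Qz\|_X,\\
\int_J|I_2|\,d\tau&\le\|k\|_X\big(\|Qg\|_{X^*}+\|g_1\|_{X^*}\big),\\
\int_J|I_3|\,d\tau&\lesssim\|V\cE\|_{X^*}\|Qz\|_X,\\
\int_J|I_4|\,d\tau&\lesssim\|\tau^{-a}\nabla N(\zeta)\|_{X^*}\|\nabla\cE\|_X+T^{-2}\|\tau^{-a}N(\zeta)\|_{X^*}\|\cE\|_X,\\
\int_J|I_5|\,d\tau&\lesssim\|V\cE\|_{X^*}\big\|\tau^{-a}|\zeta|^p\big\|_X .
\end{align*}
Each right side is $O(\eta^{1+\delta})$ by Lemma \ref{lem:V} and Proposition \ref{prop:led}. For $I_4$ we also use the bound $\|\cE\|_X\lesssim\eta^{1/2}$ from Step 5.

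By H\"older's inequality, \eqref{GN}, \eqref{zK} and \eqref{PK}, the first two terms of $I_6$ are $O(\eta^{\frac p{p+1}+\frac12})$. This is $O(\eta^{1+\delta})$ for small $\delta$, because $p>1$. With $|\ip{QRw,w'}|\le K$ and Lemma \ref{lem:S}, we obtain
\[
|I_6|+|\widetilde H-H|\lesssim(\eta^\delta+T^{-1})\eta\qquad\text{on }J.
\]
Since $QR\ge0$, \eqref{dH} implies
\[
(\tau\widetilde H)'+(a-1)P\le|\widetilde H-H|+|I_6|+2T\sum_{j=1}^5|I_j| .
\]
We integrate over $J$ and replace $\widetilde H$ by $H$ at the endpoints. This gives \eqref{PC} and proves Proposition \ref{prop:main}.\qed

\end{document}
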